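\documentclass[a4paper,10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The Reeh--Schlieder property under deformations]{The Reeh--Schlieder property under deformations of spacetime}
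\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether the Reeh--Schlieder property of a state of the Klein--Gordon field survives the passage through a smooth time-dependent gravitational field. In general it does not. For each double cone in Minkowski space there are arbitrarily small, smooth, compactly supported perturbations of the metric for which the incoming vacuum is not cyclic for that double cone. The same instability occurs near every point of every globally hyperbolic spacetime of dimension at least four, for every quasifree Hadamard state. We also prove that, for positive mass, the property does survive for a Baire generic metric. The counterexamples use antilocality to make a positive frequency wave small on an open set, and then remove the remainder exactly by solving for the metric.

\medskip
\noindent{\bf Keywords.} Reeh--Schlieder property, spacetime deformation, Hadamard states, antilocality, Runge approximation, unique continuation.

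\noindent{\bf Mathematics Subject Classification (2020)}: 81T20, 81T05, 35L05, 35B60
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Sec 1}

This work concerns a quantum field that is prepared in its vacuum and then exposed to a time-dependent gravitational field. We begin with the formulation. Let $\Sigma$ be a connected manifold of dimension $n\geq 3$, let $M=\R\times\Sigma$, let $t$ be the first coordinate, and write $\Sigma_s=\{t=s\}$. A smooth Lorentzian metric $g$ on $M$, of signature $(+,-,\dots,-)$, is called \emph{admissible} if $dt$ is timelike and every inextendible causal curve meets every $\Sigma_s$. Each globally hyperbolic spacetime can be written in this form \cite{BS05}. Given $m\geq 0$, consider the Klein--Gordon equation
\begin{equation}\label{KG}
P_gu:=\dv_g(g^{-1}du)+m^2u=0 \quad\text{in } M.
\end{equation}
A state $\omega$ of the quantized field provides a Hilbert space, a unit vector $\Omega$, and a von Neumann algebra $\cR(O)$ for each open set $O\subset M$ (see Section \ref{Sec 2}). We say that $\omega$ is \emph{cyclic for $O$} if $\cR(O)\Omega$ is dense. The state has the \emph{Reeh--Schlieder property} if it is cyclic for every nonempty open set. The vacuum of the Minkowski metric $\eta$ has this property \cite{RS61}.

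Let $g'$ be a second admissible metric with $g'=g$ for $t<s$. Exactly one state $\omega_{g'}$ of the field on $(M,g')$ agrees with $\omega$ for $t<s$, and we call it the \emph{deformed state}. If $\omega$ is the Minkowski vacuum, then $\omega_{g'}$ is the \emph{incoming vacuum} of $g'$. In that case cyclicity for $O$ is a unique continuation statement. It says that
\begin{equation}\label{UCP}
\begin{cases}
P_{g'}u=0 &\text{in } \R^{1+n},\\
u=e^{itA}A^{-1/2}\phi &\text{for } t<s,\\
u=0 &\text{in } O,
\end{cases}
\qquad A:=(m^2-\Delta)^{1/2},\quad \phi\in L^2(\R^n),
\end{equation}
forces $\phi=0$. We consider the following two questions.

\begin{itemize}
\item[\textbf{(1)}] \textbf{Persistence.} If $\omega$ has the Reeh--Schlieder property, must $\omega_{g'}$ have it, at least when $g'-g$ is small and compactly supported?
\item[\textbf{(2)}] \textbf{Generic persistence.} Does $\omega_{g'}$ have the property for a typical smooth metric $g'$?
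\end{itemize}
We show that the answer to \textbf{(1)} is no and that the answer to \textbf{(2)} is yes.

\medskip

\noindent $\bullet$ \textbf{Literature review.} For free fields, the Reeh--Schlieder theorem is tied to the \emph{antilocality} of $A$, proved by Segal and Goodman \cite{SG65}: $\phi$ and $A\phi$ cannot both vanish on a nonempty open set unless $\phi=0$. Verch \cite{Ver93} extended this to ultrastatic spacetimes, and Strohmaier \cite{Str00} treated ground and thermal states on stationary spacetimes. On real analytic spacetimes, the property follows from an analytic wave front set condition \cite{SVW02}. G\'erard and Wrochna \cite{GW19} constructed states satisfying that condition; see also \cite{SW24}. All of these results rely on a time symmetry or on analyticity.

The standard tool for general smooth metrics is the deformation argument of Fulling, Narcowich and Wald \cite{FNW81}. The closest earlier work is that of Sanders \cite{San09}. He proved that, for a given bounded region with nonempty causal complement, a deformation can be chosen so that the deformed state is cyclic for that region. He left open whether the full property passes through a deformation \cite[Section 4]{San09}. The later treatments \cite{Dap11,Few15,FV15} also obtain only this partial property. Vectors that are not cyclic are easy to write down (see for instance \cite[Section 2]{Wit18}). To our knowledge, however, no smooth metric was known whose incoming vacuum fails the property, and there was no generic positive result.

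We collect our standing assumptions.

\begin{itemize}
\item[\textbf{(S)}] The spatial dimension is $n\geq3$, the mass is $m\geq0$, and all metrics are smooth and admissible. States are quasifree and Hadamard, in the sense of Section \ref{Sec 2}. The $C^k$ norms are taken with respect to a fixed Riemannian metric on $M$.
\end{itemize}

Our first result answers \textbf{(1)}.

\begin{thm}[Failure for the incoming vacuum]\label{T1}
Assume $\mathbf{(S)}$, let $M=\R^{1+n}$, and let $\omega$ be the Minkowski vacuum. Let $O=\{|t|+|x|<R\}$ with $R>0$, and let $t_0<t_1$ with $t_0<-R$. Then there is a compact set $L\subset\{t_0<t<t_1\}$ with the following property. For all $k\in\N$ and $\eps>0$ there is a metric $g'$ with
\[
g'=\eta \text{ outside } L,\qquad \norm{g'-\eta}_{C^k}<\eps,
\]
whose incoming vacuum is not cyclic for $O$.
\end{thm}

The bound on $t_0$ cannot be increased. If $t_0>-R$, then $O$ meets the unperturbed region $\{t<t_0\}$, and $\omega_{g'}$ is cyclic for $O$ by \cite{RS61}.

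The instability does not depend on the symmetries of Minkowski space.

\begin{thm}[Instability in every spacetime]\label{T2}
Assume $\mathbf{(S)}$, and let $\omega$ be any quasifree Hadamard state on $(M,g)$. Let $p\in M$, let $U$ be a neighborhood of $p$, and let $k\in\N$ and $\eps>0$. Then there are a metric $g'$ and an open neighborhood $O$ of $p$ such that $g'=g$ outside a compact subset of $U$, $\norm{g'-g}_{C^k}<\eps$, and $\omega_{g'}$ is not cyclic for $O$.
\end{thm}

In both theorems cyclicity also fails for every open subset of $O$, in particular for small causally convex regions. The following consequence should be compared with Knight's theorem on strict localization \cite{Kni61}.

\begin{cor}[Undetectable particles]\label{Cor}
In Theorems \ref{T1} and \ref{T2} there is a unit one-particle vector $h$ such that $h$ and $\Omega$ give the same expectation value to every observable in $\cR(O)$. Moreover, $\Omega$ is not separating for the commutant $\cR(O)'$.
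\end{cor}

To answer \textbf{(2)}, fix admissible metrics $g_0$ and $\hat g$ such that all $g_0$-causal vectors are $\hat g$-timelike. Let $\cG$ be the set of smooth Lorentzian metrics that equal $g_0$ for $t\leq0$ and whose causal vectors are all $\hat g$-timelike. These metrics are admissible. We give $\cG$ the topology of $C^\infty$ convergence on compact sets.

\begin{thm}[Generic persistence]\label{T3}
Assume $\mathbf{(S)}$ and $m>0$. Let $\omega$ be a quasifree Hadamard state on $(M,g_0)$ that is cyclic for every nonempty open subset of $\{t<0\}$. Then
\[
\cG_{\mathrm{RS}}:=\{g\in\cG:\ \omega_g \text{ has the Reeh--Schlieder property}\}
\]
is a dense $G_\delta$ subset of $\cG$. Its complement is also dense.
\end{thm}

By \cite{Ver93}, this applies to the ground state of $g_0=dt^2-\gamma$, where $\gamma$ is a complete Riemannian metric on $\Sigma$, with $\hat g=c^2dt^2-\gamma$ and $c>1$. It also holds for the massless Minkowski vacuum (Remark \ref{Rmk: massless}). We impose no Einstein equation or energy condition on the metrics. The existence of Reeh--Schlieder states on a prescribed spacetime is a different question, which is not treated here.

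The proof of Theorem \ref{T1} turns antilocality against itself. By duality, antilocality shows that waves $e^{itA}\phi$ approximate every solution on compact sets. This is the mechanism behind the Runge approximation for the fractional Laplacian \cite{DSV17,GSU20}. We approximate a solution that vanishes in $O$ and whose real and imaginary parts are coordinates in an earlier slab. In these coordinates, the metric that removes the remaining error is found by integrating in one variable. The device of prescribing a solution and then solving for a coefficient is classical in counterexamples to unique continuation \cite{Pli63,AB95}. For Theorem \ref{T3}, we multiply a high frequency wave by a small oscillation of the metric to produce a prescribed low frequency source, in the spirit of Nash \cite{Nas54}.

Section \ref{Sec 2} fixes the framework and recalls the microlocal facts that we use. The equation for the metric is solved in Section \ref{Sec 3}. Theorems \ref{T1} and \ref{T2} and Corollary \ref{Cor} are proved in Section \ref{Sec 4}, and Theorem \ref{T3} in Section \ref{Sec 5}.

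\section{Preliminaries}\label{Sec 2}

\subsection{The Klein--Gordon operator}

Functions are complex valued unless stated otherwise, and they are identified with distributions through the volume density $dV_g$. We use the following standard facts \cite{BGP07}.

The Cauchy problem for $P=P_g$ is well posed on each $\Sigma_s$, with finite speed of propagation. The retarded and advanced Green operators $G^\pm=G^\pm_g$ satisfy $\supp G^\pm f\subset J^\pm(\supp f)$. The operator $E:=G^--G^+$ is antisymmetric, and its kernel in $C_c^\infty(M)$ is $PC_c^\infty(M)$. By a \emph{step function} we mean a smooth function $\theta(t)$ that equals $1$ for large negative $t$ and $0$ for large positive $t$. If $\psi$ is a smooth solution with compactly supported Cauchy data, then
\begin{equation}\label{step}
G^-[P,\theta]\psi=\theta\psi,\qquad E[P,\theta]\psi=\psi .
\end{equation}

By energy estimates and Sobolev embedding, the $C^j$ norm of a solution on a compact set is controlled by the $C^{j+n}$ norms of its data and source. The constant is uniform when the metric varies in a small $C^{j'}$ neighborhood, where $j'$ depends only on $j$ and $n$. Solutions depend continuously on the metric in $C^\infty$.

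Suppose that $dt$ is timelike for $g'$ and that $g'$ agrees with an admissible metric outside a compact set. Then $g'$ is admissible. Indeed, an inextendible causal curve on which $t$ is bounded in one direction would have an accumulation point in that compact set. Its speed with respect to $t$ is bounded near this point, so it would converge, which is impossible.

\subsection{Quasifree states}

A quasifree state is given by a Hilbert space $\cH$ and a continuous linear map $K:C_c^\infty(M)\to\cH$ with dense range such that $KP=0$ and
\begin{equation}\label{CCR}
\omega_2(f,f')-\omega_2(f',f)=i\int_M f\,Ef'\,dV_g,\qquad \omega_2(f,f'):=\langle K\bar f,Kf'\rangle .
\end{equation}
Inner products are antilinear in the first argument. The representation space is the symmetric Fock space $\mathcal F(\cH)$ with vacuum vector $\Omega$. The algebra $\cR(O)$ is generated by the Weyl operators
\[
W(f)=\exp\big(i(\mathsf a^*(Kf)+\mathsf a(Kf))\big),\qquad f\in C_c^\infty(O;\R);
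\]
see \cite{KW91}. The Minkowski vacuum corresponds to
\begin{equation}\label{vacuum}
\cH=L^2(\R^n),\qquad Kf=(2A)^{-1/2}\int_\R e^{isA}f(s,\cdot)\,ds .
\end{equation}

Each $h\in\cH$ defines a distributional solution $u_h$ of \eqref{KG} by $u_h(f):=\langle h,Kf\rangle$. The following criterion is well known.

\begin{lem}\label{Lem: criterion}
For an open set $O\subset M$, the following are equivalent:
\begin{itemize}
\item[(a)] $\omega$ is cyclic for $O$;
\item[(b)] $KC_c^\infty(O)$ is dense in $\cH$;
\item[(c)] $u_h|_O=0$ implies $h=0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\cH_O$ be the closure of $KC_c^\infty(O)$. We have
\[
W(f)\Omega=e^{-\norm{Kf}^2/2}\sum_{j\geq0}(j!)^{-1/2}(iKf)^{\otimes j}.
\]
Replace $f$ by $sf$, differentiate at $s=0$, and polarize. This shows that the closed span of these vectors is $\mathcal F(\cH_O)$, so (a) and (b) are equivalent. Condition (c) says that $\cH_O^\perp=\{0\}$.
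\end{proof}

Let $\cN^\pm$ be the set of nonzero null covectors $\xi$ with $\pm g^{-1}(\xi,dt)>0$. We use the Fourier transform with kernel $e^{-ix\cdot\xi}$. The state is \emph{Hadamard} if
\begin{equation}\label{Had}
\WF(\omega_2)\subset\cN^-\times\cN^+ ;
\end{equation}
see \cite{Rad96,FV15}. The Minkowski vacuum is Hadamard.

\subsection{The deformed state}

Let $g'=g$ for $t<s$, and let $\theta$ be a step function that vanishes for $t\geq s-1$. Define
\begin{equation}\label{Kg}
K_{g'}f:=K\big(P_g(\theta G_{g'}^-f)\big).
\end{equation}
The argument of $K$ has compact support in $\{t<s\}$. It differs from $f$ by $P_{g'}((1-\theta)G^-_{g'}f)$, which lies in $P_{g'}C_c^\infty(M)$. Hence $K_{g'}$ is the unique linear map that annihilates $P_{g'}C_c^\infty(M)$ and agrees with $K$ on $C_c^\infty(\{t<s\})$. The pair $(\cH,K_{g'})$ defines the deformed state $\omega_{g'}$.

The solution $u_h^{g'}:=\langle h,K_{g'}\,\cdot\,\rangle$ is the unique solution of $P_{g'}u=0$ that equals $u_h$ for $t<s$. If $\omega$ is Hadamard, then so is $\omega_{g'}$, by propagation of singularities \cite{FNW81,Rad96,FV15}.

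\subsection{Oscillating test functions}

A family indexed by $\lambda\geq1$ is \emph{negligible} if each of its seminorms is $O(\lambda^{-N})$ for all $N$. An \emph{oscillating family} with real phase $\varphi$ is a family $F_\lambda=e^{i\lambda\varphi}b_\lambda$ with two properties: the $b_\lambda$ are supported in a fixed compact set $L$ on which $d\varphi\neq0$, and $\lambda^{-C}b_\lambda$ is bounded in $C^\infty$ for some $C$.

\begin{lem}\label{Lem: osc}
Let $F_\lambda$ be an oscillating family.
\begin{itemize}
\item[(a)] $EF_\lambda$ is negligible on any open set that misses the null geodesics with initial covectors $(y,d\varphi(y))$, $y\in L$.
\item[(b)] If $\omega$ is Hadamard and $d\varphi\in\cN^+$ on $L$, then $\omega_2(\cdot,F_\lambda)$ is negligible in $C^\infty(M)$ and $KF_\lambda$ is negligible in $\cH$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mathcal T$ be a distribution kernel on $X\times M$. Suppose that $\WF(\mathcal T)$ contains no point $(x,\xi;y,0)$, and no point $(x,\xi;y,-d\varphi(y))$ with $y\in L$. We claim that $\mathcal TF_\lambda$ is negligible on $X$.

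After localizing, we may assume that $\mathcal T$ has small compact support in a chart. We may also assume that $\widehat{\mathcal T}(\xi,-\xi')$ decreases rapidly on the set where $\xi'\in\Gamma$ or $|\xi'|\leq c|\xi|$. Here $\Gamma$ is a conic neighborhood of $d\varphi(L)$ and $c>0$ is small. By nonstationary phase, $\widehat{F_\lambda}(\xi')=O((\lambda+|\xi'|)^{-N})$ unless $\xi'\in\Gamma$ and $|\xi'|\geq c\lambda$. Both factors are polynomially bounded, so
\[
\widehat{\mathcal T}(\xi,-\xi')\,\widehat{F_\lambda}(\xi')=O\big((\lambda+|\xi|+|\xi'|)^{-N}\big)\quad\text{for all } N .
\]
Integration in $\xi'$ proves the claim.

The wave front set of the kernel of $E$ consists of the points $(x,\xi;y,-\xi')$ such that $(x,\xi)$ and $(y,\xi')$ lie on the same null bicharacteristic \cite[Section 6.5]{DH72}. This gives (a). Part (b) follows from \eqref{Had} and the identity $\norm{KF_\lambda}^2=\omega_2(\overline{F_\lambda},F_\lambda)$.
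\end{proof}

\begin{lem}[Geometrical optics]\label{Lem: WKB}
Let $(p,\xi)\in\cN^+$. There is a real function $\varphi$ near $p$ with $d\varphi\in\cN^+$ and $d\varphi(p)=\xi$ that has the following property. For each small neighborhood $V$ of $p$ there is an oscillating family $F_\lambda$ with phase $\varphi$, supported in $V$, such that near $p$
\[
EF_\lambda=e^{i\lambda\varphi}a_\lambda+\text{negligible},\qquad a_\lambda=a_0+O(\lambda^{-1})\text{ in }C^\infty,\qquad a_0(p)=1 .
\]
\end{lem}

\begin{proof}
Solve the eikonal equation near $p$. Then solve the transport equations with initial amplitudes supported in a small neighborhood of $p$ in $\Sigma_{t(p)}$. Borel summation gives $a_\lambda$ on a thin slab $\{|t-t(p)|\leq 2\delta\}$, supported in a compact subset of $V$, such that $P(e^{i\lambda\varphi}a_\lambda)$ is negligible. Let $\psi_\lambda$ be the exact solution with the same Cauchy data on $\Sigma_{t(p)}$. It differs from $e^{i\lambda\varphi}a_\lambda$ by a negligible family on the slab.

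Take a step function $\theta$ with $\supp d\theta\subset\{|t-t(p)|\leq\delta\}$, and set $F_\lambda=[P,\theta](e^{i\lambda\varphi}a_\lambda)$. By \eqref{step}, $EF_\lambda-\psi_\lambda$ is negligible.
\end{proof}

\section{The equation for the metric and its solvability}\label{Sec 3}

In this section $g$ is admissible and $x=(x_1,\dots,x_n)$ are functions such that $(t,x)$ is a chart near the closure of a cylinder
\[
Z=(t_0,t_1)\times B_\rho,\qquad B_\rho=\{|x|<\rho\}.
\]
We fix $t_0<t_0'<t_1'<t_1$.

\subsection{Solving for the metric}

\begin{defi}
A function $v\in C^\infty(\overline Z)$ is \emph{monotone} if the $2\times2$ matrix
\[
\mathsf J(v):=\frac{\p(\re v,\im v)}{\p(x_1,x_2)}
\]
has positive definite symmetric part at each point of $\overline Z$.
\end{defi}

This is an open condition in $C^1(\overline Z)$. If $v$ is monotone and $t,x_3,\dots,x_n$ are fixed, then $(x_1,x_2)\mapsto(\re v,\im v)$ is a strictly monotone map on a disc, and hence injective. Therefore
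\begin{equation}\label{chart}
(y_0,y_1,\dots,y_n):=(t,\re v,\im v,x_3,\dots,x_n)
\end{equation}
is a chart on $Z$.

\begin{lem}\label{Lem: metric}
Let $v$ be monotone, $k\in\N$ and $\beta\in C_c^\infty(B_\rho;\R)$. There are $\eps_0,C>0$ with the following property. Let $u,F\in C^\infty(\overline Z)$, suppose that $F=0$ for $t\notin[t_0',t_1']$, and suppose that
\[
\norm{u-v}_{C^{k+2}(\overline Z)}+\norm{F}_{C^{k+2}(\overline Z)}<\eps_0 .
\]
Then there is an admissible metric $g'$ such that
\begin{itemize}
\item[(a)] $g'=g$ outside $[t_0',t_1']\times\supp\beta$, and $dV_{g'}=dV_g$;
\item[(b)] $\norm{g'-g}_{C^k}\leq C\norm{F}_{C^{k+2}(\overline Z)}$;
\item[(c)] $P_{g'}u=P_gu+F$ on $(t_0,t_1)\times\operatorname{int}\{\beta=1\}$.
\end{itemize}
\end{lem}

\begin{proof}
If $\eps_0$ is small, then $u$ is monotone. We work in the chart \eqref{chart} defined by $u$, so that $u=y_1+iy_2$. The derivatives of this chart and of its inverse, up to order $k+2$, are bounded uniformly in $u$. Write $\p_j=\p/\p y_j$, $dV_g=\mu\,dy$ and $F=F_1+iF_2$ with $F_1,F_2$ real.

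The functions $\mu\beta F_j$ have compact support in the image of $Z$, and we extend them by zero. Set
\[
c_j:=\frac{\beta}{\mu}\int_{-\infty}^{y_j}\mu\beta F_j\,dy_j\qquad (j=1,2).
\]
Since $t=y_0$ is constant on the lines of integration, $c_1$ and $c_2$ are supported in $[t_0',t_1']\times\supp\beta$. Their $C^k$ norms are at most $C\norm{F}_{C^{k+2}}$. We look for $g'$ in the form
\[
(g')^{-1}=g^{-1}+\mathsf C,\qquad \mathsf C=\sum_{j=1}^3c_j\,\p_j\otimes\p_j .
\]

The determinant of $g^{-1}+\mathsf C$ is an affine function of $c_3$. When $c_1=c_2=0$, its slope is $g(\p_3,\p_3)\det g^{-1}$. This slope is bounded away from zero, because $\p_3$ is tangent to the spacelike hypersurfaces $\Sigma_t$. Thus, for small $c_1$ and $c_2$, the equation
\[
\det(g^{-1}+\mathsf C)=\det g^{-1}
\]
has a unique solution $c_3$. It is a smooth function of $(y,c_1,c_2)$ and vanishes where $c_1=c_2=0$. This gives (a) and (b), and $g'$ is admissible if $\eps_0$ is small.

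Since the volume density is unchanged and $\p_3u=0$, we have
\[
P_{g'}u-P_gu=\dv_g(\mathsf C\,du)=\mu^{-1}\p_1(\mu c_1)+i\mu^{-1}\p_2(\mu c_2).
\]
On the interior of $\{\beta=1\}$ the right-hand side equals $F_1+iF_2$, which is (c).
\end{proof}

\subsection{Exact cancellation}

Lemma \ref{Lem: metric} gives no information where $\beta\neq1$. The next result places that set outside the causal past of the region of interest.

\begin{prop}\label{Prop: cancel}
Suppose that $\rho=\rho_0+3(t_1-t_0)$ with $\rho_0>0$, and that all $g$-causal vectors over $\overline Z$ satisfy $|dx|<2|dt|$. Let $v$ be monotone on $\overline Z$. There is a compact set $L\subset Z$, depending only on $Z$, such that for all $k\in\N$ and $\eps>0$ the following holds with some $\eps'>0$.

Let $O\subset\{t>t_1\}$ be open, with $J_g^-(O)\cap\Sigma_{t_1}\subset\{t_1\}\times B_{\rho_0}$. Let $u,w\in C^\infty(M)$ be solutions of \eqref{KG} such that
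\[
u=w \text{ in } O,\qquad \norm{u-v}_{C^{k+3}(\overline Z)}+\norm{w}_{C^{k+3}(\overline Z)}<\eps' .
\]
Then there is an admissible metric $g'$, with $g'=g$ outside $L$ and $\norm{g'-g}_{C^k}<\eps$, such that the solution of
\[
P_{g'}u'=0 \text{ in } M,\qquad u'=u \text{ for } t<t_0
\]
vanishes in $O$.
\end{prop}

\begin{proof}
Let $\rho_1=\rho_0+\frac52(t_1-t_0)$. Choose $\beta\in C_c^\infty(B_\rho;\R)$ with $\beta=1$ on $B_{\rho_1}$, and put $L=[t_0',t_1']\times\supp\beta$. Let $\chi(t)$ be smooth, with $\chi=0$ for $t\leq t_0'$ and $\chi=1$ for $t\geq t_1'$. Define
\[
\tilde u:=u-\chi w,\qquad F:=[P_g,\chi]w .
\]
Then $\tilde u=u$ for $t<t_0$, $\tilde u=0$ in $O$, and $P_g\tilde u=-F$. Both $\tilde u-v$ and $F$ are $O(\eps')$ in $C^{k+2}(\overline Z)$.

For small $\eps'$, Lemma \ref{Lem: metric} applied to $\tilde u$ and $F$ gives a metric $g'$ with $g'=g$ outside $L$ and $\norm{g'-g}_{C^k}<\eps$. By (a) and (c) of that lemma, $P_{g'}\tilde u$ is supported in the closed set
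\[
Y:=\{t_0'\leq t\leq t_1'\}\setminus\big([t_0',t_1']\times B_{\rho_1}\big).
\]

After decreasing $\eps'$, the $g'$-causal vectors over $\overline Z$ also satisfy $|dx|<2|dt|$. Since $g'=g$ for $t\geq t_1$, a past directed $g'$-causal curve starting in $O$ reaches $\Sigma_{t_1}$ inside $B_{\rho_0}$. It then stays in $\{|x|<\rho_0+2(t_1-t_0)\}$ until it reaches $\Sigma_{t_0}$. Hence $J_{g'}^-(O)\cap Y=\emptyset$.

The function $u'-\tilde u$ vanishes for $t<t_0$, and $P_{g'}(u'-\tilde u)$ is supported in $Y$. By finite speed of propagation, $u'=\tilde u=0$ in $O$.
\end{proof}

\section{From approximate to exact vanishing}\label{Sec 4}

By Lemma \ref{Lem: criterion}, it suffices to apply Proposition \ref{Prop: cancel} to a smooth nonzero solution of the form $u=u_h$. Indeed, we then have $h\neq0$ and $u_h^{g'}=u'=0$ in $O$. Below, $d\sigma$ denotes the normalized measure on $\mathbb S^{n-1}$.

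\subsection{Approximation results}

\begin{lem}[Runge approximation]\label{Lem: Runge}
Let $\omega$ be the Minkowski vacuum. Every smooth solution of $P_\eta v=0$ is a limit in $C^\infty(\R^{1+n})$ of smooth solutions of the form $u_h$.
\end{lem}

\begin{proof}
Let $\phi$ be a Schwartz function and $h=\overline{(2A)^{1/2}\phi}$. By \eqref{vacuum}, $u_h=e^{itA}\phi$. This is a smooth solution with Cauchy data $(\phi,iA\phi)$. By well-posedness, it suffices to show that these data are dense in $C^\infty(\R^n)^2$.

Suppose that compactly supported distributions $T_0,T_1$ satisfy $T_0(\phi)+iT_1(A\phi)=0$ for all $\phi$. Then $\widehat T_0=-i(m^2+|\xi|^2)^{1/2}\,\widehat T_1$ on $\R^n$. If $T_1\neq0$, choose a nonzero $\xi'\in\R^{n-1}$ such that the entire function $\widehat T_1(\cdot,\xi')$ is not identically zero. For all $z\in\C$,
\[
\widehat T_0(z,\xi')^2=-(z^2+m^2+|\xi'|^2)\,\widehat T_1(z,\xi')^2 .
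\]
At $z=i(m^2+|\xi'|^2)^{1/2}$ the right-hand side has a zero of odd order, so it cannot be a square. Thus $T_1=0$, and then $T_0=0$. The Hahn--Banach theorem gives the density.
\end{proof}

For a general state we use finite jets instead, and the Hadamard condition takes the place of antilocality. Translate $t$ so that $t(p)=0$, and complete $t$ to a chart $(t,x)$ centered at $p$ in which $g(p)$ is a positive multiple of $\eta$. For $\ell\in\N$ put
\begin{equation}\label{Q}
Q_\ell(t,x):=\int_{\mathbb S^{n-1}}(\sigma_1+i\sigma_2)(t+\sigma\cdot x)^\ell\,d\sigma .
\end{equation}

\begin{lem}[Prescribed jets]\label{Lem: jets}
Let $\omega$ be Hadamard. For each $\ell$ there is $h\in\cH$ such that $u_h$ is smooth and $u_h=Q_\ell+O(|(t,x)|^{\ell+1})$ at $p$.
\end{lem}

\begin{proof}
For $F\in C_c^\infty(M)$, the identity \eqref{CCR} gives
\begin{equation}\label{uF}
u_{K\bar F}=\omega_2(F,\cdot)=\omega_2(\cdot,F)-iEF .
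\end{equation}
This function depends linearly on $F$. It is smooth, because no point of $\WF(\omega_2)$ has a vanishing component. Its Taylor polynomials of degree $\ell$ at $p$ therefore form a complex vector space $\mathcal J$, and we must show that $Q_\ell\in\mathcal J$.

A linear functional on polynomials of degree at most $\ell$ has the form $u\mapsto(q(D)u)(0)$, where $D=-i\p$ and $\deg q\leq\ell$. Suppose that it annihilates $\mathcal J$, and let $q_\ell$ be the homogeneous part of $q$ of degree $\ell$. Given $\sigma\in\mathbb S^{n-1}$, take $F_\lambda$ from Lemma \ref{Lem: WKB} with $\xi=(1,\sigma)$. By \eqref{uF} and Lemma \ref{Lem: osc}(b), near $p$ we have
\[
u_{K\overline{F_\lambda}}=-ie^{i\lambda\varphi}a_\lambda+\text{negligible}.
\]
Applying the functional gives $\lambda^\ell q_\ell(1,\sigma)=O(\lambda^{\ell-1})$, so $q_\ell(1,\sigma)=0$. Consequently
\[
(q(D)Q_\ell)(0)=(-i)^\ell\,\ell!\int_{\mathbb S^{n-1}}(\sigma_1+i\sigma_2)\,q_\ell(1,\sigma)\,d\sigma=0 .
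\]
Every functional that annihilates $\mathcal J$ thus annihilates $Q_\ell$. Hence $Q_\ell\in\mathcal J$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

\begin{proof}[Proof of Theorem \ref{T1}]
After decreasing $t_1$, we may assume that $t_1<-R$. Put $\rho_0=R+|t_1|$. Then $O$ and the cylinder $Z$ satisfy the geometric assumptions of Proposition \ref{Prop: cancel}.

\medskip
\noindent{\it Claim. There is a smooth solution $v$ of $P_\eta v=0$ that vanishes in $O$ and is monotone on $\overline Z$.}
\medskip

For $\lambda\geq1$ let $\kappa=(\lambda^2+m^2)^{1/2}$, and consider the solution
\[
v_\lambda(t,x):=e^{-\lambda t}\int_{\mathbb S^{n-1}}(\sigma_1+i\sigma_2)e^{\kappa\sigma\cdot x}\,d\sigma .
\]
Using the symmetry $\sigma\mapsto-\sigma$, we find that on $\overline Z$
\begin{equation}\label{lower}
\mathsf J(v_\lambda)=\kappa e^{-\lambda t}\Big(\int_{\mathbb S^{n-1}}\sigma_i\sigma_j\cosh(\kappa\sigma\cdot x)\,d\sigma\Big)_{i,j=1,2}\geq\frac{\kappa}{n}\,e^{\lambda|t_1|}\,\mathbf I_2 .
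\end{equation}

Fix $R<R'<|t_1|$ and $\zeta\in C_c^\infty(B_{R'})$ with $\zeta=1$ on $B_R$. Let $r_\lambda$ be the solution with Cauchy data $\zeta\cdot(v_\lambda,\p_tv_\lambda)$ on $\Sigma_0$. Then $r_\lambda=v_\lambda$ in $O$, and the energy estimate gives
\[
\norm{r_\lambda}_{C^1(\overline Z)}\leq C\kappa^{C}e^{\kappa R'} .
\]
Since $\kappa\leq\lambda+m$ and $R'<|t_1|$, the ratio of this bound to the lower bound in \eqref{lower} tends to zero as $\lambda\to\infty$. Thus $v:=v_\lambda-r_\lambda$ proves the claim for a sufficiently large $\lambda$.

By Lemma \ref{Lem: Runge}, there are smooth solutions $u_j=u_{h_j}$ that converge to $v$ in $C^\infty(\R^{1+n})$. The solutions $w_j:=u_j-v$ tend to zero and agree with $u_j$ in $O$. Given $k$ and $\eps$, Proposition \ref{Prop: cancel} applies to $u_j$ and $w_j$ for all large $j$. Since $v\neq0$, we have $h_j\neq0$ for large $j$. The resulting metric $g'$ satisfies $u_{h_j}^{g'}=0$ in $O$, so $\omega_{g'}$ is not cyclic for $O$.
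\end{proof}

\subsection{Proofs of Theorem \ref{T2} and Corollary \ref{Cor}}

\begin{proof}[Proof of Theorem \ref{T2}]
We use the chart chosen before \eqref{Q}. Fix an odd integer $\ell\geq k+n+5$, and let $u=u_h$ be given by Lemma \ref{Lem: jets}. Since $\ell-1$ is even, the matrix
\[
\mathsf J(Q_\ell)=\ell\Big(\int_{\mathbb S^{n-1}}\sigma_i\sigma_j(t+\sigma\cdot x)^{\ell-1}\,d\sigma\Big)_{i,j=1,2}
\]
is positive definite for $(t,x)\neq0$. It is homogeneous of degree $\ell-1$.

For $\delta>0$ let $Z=(-2\delta,-\delta)\times B_{6\delta}$ and $\rho_0=3\delta$. On $\overline Z$ we have
\[
\mathsf J(Q_\ell)\geq c\,\delta^{\ell-1}\mathbf I_2,\qquad \mathsf J(u)-\mathsf J(Q_\ell)=O(\delta^\ell),
\]
with $c>0$ independent of $\delta$. Fix $\delta$ so small that $u$ is monotone on $\overline Z$, that $\{|t|\leq2\delta,\ |x|\leq6\delta\}$ lies in $U$, and that causal vectors over this set satisfy $|dx|<2|dt|$. In particular $h\neq0$.

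For $0<r<\delta$ let $O_r=\{|t|<r/4,\ |x|<r/4\}$. By the bound on causal vectors, $O_r$ lies in the domain of dependence of $\{0\}\times B_r$, and
\[
J^-(O_r)\cap\Sigma_{-\delta}\subset\{-\delta\}\times B_{3\delta}.
\]
Choose $\zeta\in C_c^\infty(B_2)$ with $\zeta=1$ on $B_1$. Let $w_r$ be the solution with Cauchy data $\zeta(x/r)(u,\p_tu)$ on $\Sigma_0$. Then $w_r=u$ in $O_r$.

Since $u$ vanishes to order $\ell$ at $p$, these data are $O(r^{\ell-1-j})$ in $C^j$ for $j\leq\ell-1$. Taking $j=k+n+3$, we obtain
\[
\norm{w_r}_{C^{k+3}(\overline Z)}\leq Cr^{\ell-k-n-4}\to0\quad\text{as } r\to0 .
\]
For small $r$, Proposition \ref{Prop: cancel} therefore applies with $v=u$, $w=w_r$ and $O=O_r$. It gives a metric $g'$ of the required size and support with $u_h^{g'}=0$ in $O_r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
In both cases we have found a unit vector $h$ orthogonal to $K_{g'}C_c^\infty(O)$. Write $\mathcal F(\cH)=\mathcal F(\C h)\otimes\mathcal F(h^\perp)$. The Weyl operators that generate $\cR(O)$ act on the second factor only. The vectors $h$ and $\Omega$ are both products whose second factor is the vacuum of $\mathcal F(h^\perp)$, so they define the same state on $\cR(O)$. The projection onto $\C h\otimes\mathcal F(h^\perp)$ is a nonzero element of $\cR(O)'$ that annihilates $\Omega$.
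\end{proof}

\section{Generic validity and dense failure}\label{Sec 5}

The cone condition defining $\cG$ is open over each compact subset of $M$. Hence $\cG$ is a $G_\delta$ subset of a closed affine subspace of a Fr\'echet space, and so it is a Baire space. For a nonempty open set $O$, a vector $h\in\cH$ and $\eps>0$, put
\[
\cG(O,h,\eps):=\{g\in\cG:\ \norm{K_gf-h}<\eps \text{ for some } f\in C_c^\infty(O)\}.
\]
For fixed $f$, the function $G_g^-f$ is supported in $J^-_{\hat g}(\supp f)$ and depends continuously on $g$. By \eqref{Kg}, the set $\cG(O,h,\eps)$ is open.

\begin{prop}\label{Prop: dense}
Under the assumptions of Theorem \ref{T3}, each set $\cG(O,h,\eps)$ is dense in $\cG$.
\end{prop}

\begin{proof}
If $O$ meets $\{t<0\}$, then $\cG(O,h,\eps)=\cG$ by assumption. Otherwise, choose $q\in O$ with $t(q)>0$. Fix $g\in\cG$ and $k\in\N$. We will find elements of $\cG(O,h,\eps)$ that agree with $g$ outside a fixed compact set and converge to $g$ in $C^k$. The symbols $P$, $G^-$, $E$ and $\dv$ refer to $g$. Recall that $\omega_g$ is Hadamard.

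Take a null geodesic through $q$. Let $p$ be its intersection with $\Sigma_0$, and let $\xi\in\cN^+$ be cotangent to it at $p$. Let $\varphi$ be the phase given by Lemma \ref{Lem: WKB}.

\medskip
\noindent{\it Claim 1. There are $f_\lambda\in C_c^\infty(O)$ and a neighborhood $V_0$ of $p$ such that $K_gf_\lambda$ is negligible and
\begin{equation}\label{beam}
G^-f_\lambda=e^{i\lambda\varphi}a_\lambda+\text{negligible}\quad\text{in } V_0,
\end{equation}
where $a_\lambda=a_0+O(\lambda^{-1})$ in $C^\infty(V_0)$ and $a_0$ does not vanish.}
\medskip

By continuity of the geodesic flow, we can choose $\delta\in(0,t(q)/2)$, a compact set $L\subset O$ and a neighborhood $V$ of $p$ with the following property. The null geodesics with initial covectors $(y,d\varphi(y))$, $y\in V$, lie in $L$ when $|t-t(q)|\leq\delta$. Let $F_\lambda$ be given by Lemma \ref{Lem: WKB} for this $V$, and set $\psi_\lambda=EF_\lambda$.

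Take a step function $\theta$ with $\supp d\theta\subset\{|t-t(q)|<\delta\}$, and $\beta\in C_c^\infty(O)$ with $\beta=1$ near $L$. Define
\[
f_\lambda:=\beta\,[P,\theta]\psi_\lambda .
\]
By Lemma \ref{Lem: osc}(a), $f_\lambda-[P,\theta]\psi_\lambda$ is negligible, and it has support in a fixed compact set. By \eqref{step}, $G^-f_\lambda-\theta\psi_\lambda$ is negligible. This gives \eqref{beam}.

The identity \eqref{step} also shows that $[P,\theta]\psi_\lambda-F_\lambda$ lies in the kernel of $E$, and hence in $PC_c^\infty(M)$. Therefore $K_gf_\lambda-K_gF_\lambda$ is negligible. Lemma \ref{Lem: osc}(b) completes the proof of the claim.

After shrinking $V_0$, we may choose real vector fields $Y_1,Y_2$ on $V_0$ such that $Y_1\varphi=1$, $Y_2\varphi=0$, and $Y_2$ is spacelike. Put $V_+=V_0\cap\{t>0\}$.

\medskip
\noindent{\it Claim 2. The vectors $K_g\dv X$, where $X$ is a smooth complex vector field with compact support in $V_+$, are dense in $\cH$.}
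\medskip

Let $h'$ be orthogonal to all of these vectors, and let $u=u^g_{h'}$. Then $du=0$ in $V_+$. Since $Pu=0$ and $m>0$, it follows that $u=0$ in $V_+$. For small $s>0$, the domain of dependence of $V_+\cap\Sigma_s$ contains a neighborhood of $p$. Hence $u$ vanishes on a nonempty open subset of $\{t<0\}$, where it equals $u_{h'}$. By assumption and Lemma \ref{Lem: criterion}, $h'=0$. This proves the claim.

Fix such a vector field $X$ with $\norm{K_g\dv X-h}<\eps/2$. With $X'=X/a_0$, define
\[
\mathsf B:=Y_1\otimes X'+X'\otimes Y_1-(X'\varphi)\,Y_1\otimes Y_1+c\,Y_2\otimes Y_2,
\]
where the function $c$ is chosen so that $\operatorname{tr}_g\mathsf B=0$. Then $\mathsf B$ is symmetric, it has compact support in $V_+$, and $a_0\mathsf B\,d\varphi=X$. For an integer $N$ to be fixed below, and for large $\lambda$, define $g_\lambda$ by
\[
g_\lambda^{-1}:=\kappa_\lambda\big(g^{-1}+\lambda^{-N}\mathsf C_\lambda\big),\qquad \mathsf C_\lambda:=e^{-i\lambda\varphi}\mathsf B+e^{i\lambda\varphi}\overline{\mathsf B}.
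\]
Here $\kappa_\lambda>0$ is the function for which $dV_{g_\lambda}=dV_g$. The tensor $\mathsf C_\lambda$ is real and trace free. Therefore, for each $j$,
\begin{equation}\label{sizes}
\norm{g_\lambda-g}_{C^j}=O(\lambda^{j-N}),\qquad \norm{\kappa_\lambda-1}_{C^j}=O(\lambda^{j-2N}).
\end{equation}
Moreover, $g_\lambda=g$ outside $\supp\mathsf B$, and $g_\lambda\in\cG$ for large $\lambda$.

\medskip
\noindent{\it Claim 3. If $N$ is large enough, then $K_{g_\lambda}(i\lambda^{N-1}f_\lambda)\to K_g\dv X$ as $\lambda\to\infty$.}
\medskip

Let $D_\lambda:=P_{g_\lambda}-P=\dv\big((g_\lambda^{-1}-g^{-1})\,d\,\cdot\big)$. For $f\in C_c^\infty(M)$, uniqueness for the backward Cauchy problem gives
\[
G^-_{g_\lambda}f=G^-\big(f-D_\lambda G^-_{g_\lambda}f\big),\qquad G^-_{g_\lambda}f=G^-f-G^-_{g_\lambda}D_\lambda G^-f .
\]
The first identity and \eqref{Kg} show that $K_{g_\lambda}f=K_g(f-D_\lambda G^-_{g_\lambda}f)$. Inserting the second identity, we get
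\begin{equation}\label{Born}
K_{g_\lambda}f_\lambda=K_gf_\lambda-K_gD_\lambda G^-f_\lambda+K_gD_\lambda G^-_{g_\lambda}D_\lambda G^-f_\lambda .
\end{equation}
The first term on the right is negligible by Claim 1.

On functions supported in $\supp\mathsf B$, the map $K_g$ is bounded by a $C^{j_0}$ norm for some $j_0$. If $N$ exceeds a number depending only on $j_0$ and $n$, then \eqref{sizes} shows that the energy estimates for $G^-_{g_\lambda}$ needed here are uniform for large $\lambda$. By \eqref{beam} and \eqref{sizes}, the last term in \eqref{Born} is then $O(\lambda^{C_0-2N})$, where $C_0$ does not depend on $N$.

After increasing $C_0$, the same two formulas give
\[
D_\lambda G^-f_\lambda=\lambda^{-N}\dv\big(\mathsf C_\lambda\,d(e^{i\lambda\varphi}a_\lambda)\big)+O(\lambda^{C_0-2N})\quad\text{in } C^{j_0}.
\]
We compute
\begin{align*}
\dv\big(\mathsf C_\lambda\,d(e^{i\lambda\varphi}a_\lambda)\big)
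&=\dv\big(\mathsf B(i\lambda a_\lambda\,d\varphi+da_\lambda)\big)+e^{2i\lambda\varphi}b_\lambda\\
&=i\lambda\dv X+O(1)+e^{2i\lambda\varphi}b_\lambda ,
\end{align*}
where $b_\lambda=O(\lambda^2)$. Both bounds hold in $C^\infty$, and all terms are supported in $\supp\mathsf B$. The vector $K_g(e^{2i\lambda\varphi}b_\lambda)$ is negligible by Lemma \ref{Lem: osc}(b). Multiplying \eqref{Born} by $i\lambda^{N-1}$, we obtain
\[
K_{g_\lambda}(i\lambda^{N-1}f_\lambda)=K_g\dv X+O(\lambda^{-1})+O(\lambda^{C_0-N-1}).
\]
This proves the claim, provided that also $N\geq C_0$.

Finally, fix $N>k$ as in Claim 3. Then $g_\lambda\in\cG(O,h,\eps)$ for large $\lambda$, and $g_\lambda\to g$ in $C^k$ by \eqref{sizes}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The space $\cH$ is separable, since it contains a dense continuous image of $C_c^\infty(M)$. Let $\{O_i\}$ be a countable base of nonempty open subsets of $M$, and let $\{h_j\}$ be dense in $\cH$. By Lemma \ref{Lem: criterion},
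\[
\cG_{\mathrm{RS}}=\bigcap_{i,j,l\geq1}\cG(O_i,h_j,1/l).
\]
This is a dense $G_\delta$ set, by Proposition \ref{Prop: dense} and the Baire category theorem.

Given $g\in\cG$, apply Theorem \ref{T2} to the Hadamard state $\omega_g$ and a relatively compact open set $U\subset\{t>0\}$. The resulting metrics $g'$ are arbitrarily close to $g$, and they belong to $\cG$ when $\eps$ is small. Since $(\omega_g)_{g'}=\omega_{g'}$, they do not belong to $\cG_{\mathrm{RS}}$.
\end{proof}

\begin{rmk}\label{Rmk: massless}
The assumption $m>0$ was used only in Claim 2. If $m=0$, the argument there shows that $u_{h'}$ is constant on a nonempty open subset of $\{t<0\}$. For the Minkowski vacuum this still implies $h'=0$. Indeed, for small $s$, the solution $u_{h'}(\cdot+s,\cdot)-u_{h'}$ corresponds to the vector $(e^{-isA}-1)h'$ and vanishes on an open set. Thus $(e^{-isA}-1)h'=0$, and so $h'=0$ because $A$ has no eigenvalues. Hence Theorem \ref{T3} also holds for the massless Minkowski vacuum.
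\end{rmk}

\end{document}
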